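\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\capa}{cap}

\title{\bf Windings of random walks on the randomly oriented Manhattan lattice and on planar graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove the analogue of Spitzer's winding law for the randomly oriented Manhattan lattice: under the annealed law, the winding angle at time $n$ is asymptotically Gaussian, with variance of order $\log n$. We also show that for any Markov chain on a planar directed graph, the winding number around a face at the starting vertex, up to an exit time, is a sum of independent Bernoulli and signed geometric variables. This gives the complete list of scaling limits of such winding numbers.
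\end{abstract}

\section{Introduction}

The angle swept by a planar Brownian motion around a point is of order $\log t$, and Spitzer \cite{Spitzer} found that on this scale it has a Cauchy limit. A lattice walk cannot make the very small turns that produce the Cauchy tails. For simple random walk the scale is unchanged, but the limit is the hyperbolic secant law, by a theorem of B\'elisle \cite{Belisle}. Exact formulas for that walk are given in \cite{Budd}.

Much less is known when the edges are one-way. Walks on oriented lattices go back to the model of Matheron and de Marsily \cite{MdM} and to the work of Campanino and Petritis \cite{CP}. Bosi, Hu and Peres \cite{BHP} studied windings on two deterministic oriented lattices, $\mathbb G_1$ and $\mathbb G_2$. They obtained a law of large numbers for the first, and a limit law for a continuous analogue of the second. In both cases the walk can be analyzed through its returns to an axis.

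No such reduction is available for the randomly oriented Manhattan lattice of Redner \cite{Redner}, where every line of $\Z^2$ has a random direction and each coordinate of the walk drives the other. Redner predicted a displacement of order $n^{2/3}$. Ledger, T\'oth and Valk\'o \cite{LTV} proved that the walk is superdiffusive, and Bou-Rabee and Peres \cite{BP} recently proved that it is transient. In three dimensions an invariance principle is known \cite{Nguyen}. We know of no earlier theorem on the windings of the planar walk.

In this paper we find its winding law. We then take up the question, discussed in \cite{BHP}, of how the various winding laws are related, and determine all the laws that a planar Markov chain can produce at exit times.

\subsection{Models and results}

Let $u(x)$ and $v(y)$, for $x,y\in\Z$, be independent uniform signs. The directed graph $\mathbb M$ has vertex set $\Z^2$, with edges from $(x,y)$ to $(x+v(y),y)$ and to $(x,y+u(x))$. The walk $(X_n)$ takes each outgoing edge with probability $1/2$, and we interpolate it linearly. We write $P_z,E_z$ for its law from $z$ in a fixed environment. We write $\PP,\EE$ for the joint, or annealed, law of the environment and of the walk from the origin. Let $\theta_n$ be the signed angle swept around $o=(1/2,1/2)$ up to time $n$.

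\begin{theorem}\label{main}
We have $\EE\theta_n=0$, and there are $c,C>0$ such that $c\log n\le\EE\theta_n^2\le C\log n$ for all large $n$. Under $\PP$,
$$\frac{\theta_n}{(\EE\theta_n^2)^{1/2}}\overset{d}{\implies}\mathcal N(0,1).$$
\end{theorem}

Thus the random orientations change both the scale and the shape of B\'elisle's law. A Gaussian law is expected whenever the dyadic scales contribute independent angles of order one; see \cite{DK} for this heuristic in the case of polymers. The main difficulty here is to show that one scale contributes an angle of order one, since the walk might be held for many turns in a vortex. The theorem is annealed. We do not prove a quenched version, nor that $\EE\theta_n^2/\log n$ converges.

The proof rests on a Poincar\'e inequality for $\mathbb M$, Proposition \ref{poincare}. It yields the following estimates, which we use along the way. Let $G$ be the Green function, and let $T_k$ be the exit time from $Q_k=[-2^k,2^k]^2$.

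\begin{proposition}\label{scale}
For every $p<\infty$ we have $(\EE\, G(0,y)^p)^{1/p}\le C_p(1+|y|)^{-1/2}$. Moreover,
$$\EE T_k\le C2^{3k/2}\qquad\text{and}\qquad\PP(T_k\le n)\le Cn2^{-3k/2}.$$
\end{proposition}

These bounds agree with Redner's prediction. The first one implies the transience theorem of \cite{BP}, which we do not use.

\vspace{.1in}

Now let $\mathbb G$ be any directed graph drawn in the plane without crossings, with polygonal edges, finitely many of which meet each bounded set. Run any Markov chain along its edges from a vertex $x_0$. Let $o$ be a point off the graph. Let $D$ be a bounded convex open set containing an arc from $o$ to $x_0$ that meets the graph only at $x_0$. Assume that the interpolated path hits $\partial D$ almost surely. Follow the argument of $X-o$ continuously until that moment, call its final value $\Theta$, and define the \emph{winding number} $W=\lfloor\Theta/2\pi\rfloor$.

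\begin{theorem}\label{structure}
There are an integer $m$, signs $\varepsilon_j$, and finitely many independent Bernoulli variables $\beta_i$ and geometric variables $\gamma_j$ such that
$$W\overset{d}{=}m+\sum_i\beta_i+\sum_j\varepsilon_j\gamma_j .$$
\end{theorem}

No reversibility, ellipticity or homogeneity is assumed. The theorem applies to simple random walk, to $\mathbb G_1$ and $\mathbb G_2$, and to every realization of $\mathbb M$.

\begin{theorem}\label{limits}
Let $W_n$ be winding numbers as above, where the graph, the chain and the domain may depend on $n$. Suppose that $b_n\to\infty$ and that $(W_n-a_n)/b_n$ converges in law. Then all its moments converge, and the limit is the law of
\begin{equation}\label{PF}
a+\sigma Z+\sum_{j\ge1}c_j(\mathbf e_j-1),\qquad\sum_jc_j^2<\infty,
\end{equation}
where $a,\sigma,c_j$ are real, $Z$ is standard normal, the $\mathbf e_j$ are standard exponential, and all are independent. Every law of the form \eqref{PF} occurs.
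\end{theorem}

The nondegenerate laws \eqref{PF} are the P\'olya frequency laws of Schoenberg \cite{Schoenberg}. The hyperbolic secant law has $\sigma=0$ and coefficients $\pm2/(\pi(2j-1))$. The big winding law in \cite[Theorem 3]{BHP} has $\sigma=0$ and coefficients $8/(\pi(2j-1))^2$. The Gaussian law has no exponential terms. The Cauchy law, and the L\'evy law that \cite{BHP} obtains for the total winding of a continuous process, are not on the list.

Theorem \ref{structure} comes from combining theorems of Fomin \cite{Fomin} and Edrei \cite{Edrei}. Closely related are Kenyon's theorem on the real roots of the Laplacian determinant of an annular electrical network \cite{Kenyon}, the total positivity of cylindric networks \cite{LP}, and the log-concavity of exit probabilities in \cite{CPP}.

\subsection{Organization of the paper}

Section \ref{sec:M} treats $\mathbb M$. After the preliminaries of Section \ref{sec:stream}, we state the Poincar\'e inequality in Section \ref{sec:poincare} and reduce it to one lemma. Section \ref{sec:green} derives Proposition \ref{scale}. In Sections \ref{sec:aux} and \ref{sec:mixing} we split the angle according to scale and show that distant scales are almost independent. Theorem \ref{main} is proved in Section \ref{sec:wind}.

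Section \ref{sec:planar} proves Theorems \ref{structure} and \ref{limits} and can be read on its own. The two appendices prove the lemma behind the Poincar\'e inequality.

\section{Random walk on $\mathbb M$}\label{sec:M}

\subsection{The stream function}\label{sec:stream}

For $F:\Z^2\to\R$ put
$$\cL F(z)=\sum_{z\to w}(F(w)-F(z)),\qquad\Gamma F(z)=\sum_{z\to w}(F(w)-F(z))^2 .$$
Then $\Gamma F=\cL(F^2)-2F\cL F$. Every vertex has two incoming edges, so the walk is doubly stochastic. The adjoint $\cL^*$ is obtained by reversing all lines, which preserves the law of the environment. For finitely supported $F$,
\begin{equation}\label{energy}
\sum_{\Z^2}\cL F=0,\qquad\sum_{\Z^2}\Gamma F=-2\sum_{\Z^2}F\cL F .
\end{equation}
Taylor's formula gives
\begin{equation}\label{chain}
|\cL\psi(F)|\le\|\psi'\|_\infty|\cL F|+\|\psi''\|_\infty\Gamma F,\qquad\Gamma\psi(F)\le\|\psi'\|_\infty^2\Gamma F .
\end{equation}
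We fix a smooth nondecreasing $\phi$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$.

\emph{Scales} $\ell,L$ are always powers of two, at least $1$. A \emph{square of scale $L$} is $Q=z+[-L,L]^2$ with $z\in\Z^2$, and $aQ$ is its concentric dilate. Sums over a square run over its vertices. Let $\cB_\ell$ be the set of squares of scale $\ell$ centered in $\ell\Z^2$. We write $\osc_AF$ for the diameter of $F(A)$.

Define simple random walks $U,V$ by $U(0)=V(0)=0$, $U(x)-U(x-1)=-u(x)$ and $V(y)-V(y-1)=v(y)$, and interpolate them linearly. The \emph{stream function} is
$$H(x,y)=U(x)+V(y).$$
Give each face the value of $H$ at its lower left corner. This value increases by one whenever an edge is crossed from its right to its left. For a polygonal path $\sigma$ that avoids the vertices and crosses the edges transversally, set
$$\int_\sigma F\,dH=\sum\pm F(e^+).$$
The sum runs over the crossings, $e^+$ is the head of the crossed edge, and the sign is that of the change in the face value. If $\sigma$ is a counterclockwise Jordan curve enclosing the vertex set $S$, then
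\begin{equation}\label{stokes}
\oint_\sigma F\,dH=\sum_{e\text{ leaving }S}F(e^+)-\sum_{e\text{ entering }S}F(e^+)=\sum_S\cL F .
\end{equation}

Call a family of random variables \emph{moderate} if it is bounded in $L^p(\PP)$ for every $p<\infty$. The letter $\cK$ denotes a function of the environment and of the square under consideration that is moderate as the square varies. It may change from line to line. If $(\xi_B)$ is moderate, $\epsilon>0$ and $Q$ has scale $L$, then
\begin{equation}\label{maximal}
\xi_B\le\cK(L/\ell)^\epsilon\quad\text{for all $\ell\le L$ and all $B\in\cB_\ell$ meeting $3Q$.}
\end{equation}
Indeed, the $p$-th moment of the best $\cK$ is at most $C_p\sum_\ell(L/\ell)^{2-\epsilon p}$. Let $\omega(\ell)$ be the largest oscillation of $U$ or $V$ on an interval of length at most $\ell$ in the corresponding projection of $3Q$. By \eqref{maximal},
\begin{equation}\label{holder}
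\omega(\ell)\le\cK\sqrt\ell\,(L/\ell)^\epsilon\qquad(0<\ell\le6L).
\end{equation}

A \emph{dual line} is a horizontal or vertical line with half-integer coordinate.

\begin{lemma}\label{young}
Let $\sigma\subset2Q$ be a segment of a dual line that crosses $N$ edges. Then
$$\Big|\int_\sigma F\,dH\Big|\le\omega(N)\|F\|_\infty+C\sum_{\ell\le2N}\omega(\ell)\sum_{B\in\cB_\ell,\ B\cap\sigma\ne\emptyset}\osc_BF .$$
\end{lemma}

\begin{proof}
Group the edges into consecutive blocks of $\ell$, starting from the first edge. Let $I_\ell$ be the sum obtained by replacing $F(e^+)$ with its value on the first edge of its block. Then $I_1$ is the integral, and $|I_\ell|\le\omega(N)\|F\|_\infty$ when $\ell\ge N$. Each block of $\ell$ edges lies in some $B\in\cB_\ell$ and contributes at most $\omega(\ell)\osc_BF$ to $|I_{\ell/2}-I_\ell|$. Each $B$ is used boundedly many times.
\end{proof}

\subsection{Poincar\'e inequality: outline of proof}\label{sec:poincare}

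Call $F$ \emph{monotone} in a square if each vertex $z$ of the square is joined to its boundary by a lattice path on which $F\ge F(z)$, and by one on which $F\le F(z)$. These paths may ignore orientations. The property passes to subsquares and to $\psi(F)$ for nondecreasing $\psi$.

If $\cL F\ge0$ in the square, the first path exists. Otherwise, maximize $F$ over the vertices reachable from $z$ by directed paths in $\{F\ge F(z)\}$. Both out-neighbors of a maximizer are maximizers, and following a line leads to the boundary. In particular, harmonic functions ($\cL F=0$) are monotone.

For $Q$ of scale $L$, let $K(Q)$ be the least constant such that
\begin{equation}\label{PI}
\sqrt L\,(\osc_QF)^2\le K(Q)\sum_{3Q}\big(\osc_QF\cdot|\cL F|+\Gamma F\big)
\end{equation}
for all $F$ that are monotone in $3Q$. Cauchy--Schwarz along a path gives $K(Q)\le4L^{3/2}$.

\begin{proposition}\label{poincare}
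The variables $K(Q)$ are moderate.
\end{proposition}

The factor $\sqrt L$ in \eqref{PI} is the typical net flux across a side of $Q$. We argue by induction on the scale, and the inductive step is the following lemma.

\begin{lemma}\label{key}
There are $\kappa>0$ and $A\ge1$ with the following property. Let $M$ be a power of two and let $Q$ have scale $L\ge M^A$. For every $p$, with probability at least $1-C_pM^{-p}$, no $F$ that is monotone in $3Q$, with $\min_QF=0$ and $\max_QF=1$, satisfies both
\begin{align}
\sum_{3Q}(|\cL F|+\Gamma F)&\le M^{-A}\sqrt L,\label{small}\\
\sum_{B\in\cB_\ell,\ B\cap2Q\ne\emptyset}(\osc_BF)^2&\le M(L/\ell)^{1/2+\kappa}\quad\text{for all }\ell\le L/4.\label{regular}
\end{align}
\end{lemma}

The idea is as follows. By \eqref{stokes} and \eqref{small}, $H$ is almost constant on most level curves of $F$. Together with \eqref{regular}, this forces those curves to have dimension close to one. But every level curve of $H$ has dimension bounded away from one. The last fact is proved in Appendix \ref{app:A}, and the lemma in Appendix \ref{app:B}.

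\begin{proof}[Proof of Proposition \ref{poincare}]
Let $M_0$ be a large constant. Let $M(Q)$ be the least power of two $M\ge M_0$ such that either $L<M^A$ or no function as in Lemma \ref{key} exists. These variables are moderate. We claim that
\begin{equation}\label{recursion}
K(Q)\le\Lambda:=\max\Big\{M(Q)^{2A},\ \max_{\ell\le L/4}\ \max_{B\in\cB_\ell,\ B\cap2Q\ne\emptyset}(\ell/L)^\kappa K(B)\Big\}.
\end{equation}
If $L<M(Q)^A$, this follows from $K(Q)\le4L^{3/2}$. Otherwise suppose $K(Q)>\Lambda$. Then some monotone $F$ with $\min_QF=0$ and $\max_QF=1$ has $\sum_{3Q}(|\cL F|+\Gamma F)\le\sqrt L/\Lambda$. Compose $F$ with a fixed smooth nondecreasing function that is the identity on $[0,1]$ and has zero derivative outside $[-1,2]$. By \eqref{chain}, the new $F$ is bounded by $C$ and the sum is at most $C\sqrt L/\Lambda$. This gives \eqref{small}. For fixed $\ell$, the squares $3B$ lie in $3Q$ and have bounded overlap, so summing \eqref{PI} over $B$ gives \eqref{regular}. This contradiction proves \eqref{recursion}.

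Iterating \eqref{recursion}, we bound $K(Q)$ by the maximum of $M(Q)^{2A}$ and of $(\ell/L)^\kappa M(B)^{2A}$ over $\ell\le L$ and $B\in\cB_\ell$ inside $3Q$. Now apply \eqref{maximal}.
\end{proof}

\subsection{Green function and capacity}\label{sec:green}

For $y\in Q$, let $e_Q(y)$ be the $P_y$-probability of leaving $3Q$ before returning to $Q$, and put $\capa(Q)=\sum_Qe_Q$. Let $N_Q$ count the \emph{passages} through $Q$: the first visit to $Q$, and each later visit such that the walk has been outside $3Q$ since the preceding visit. Each passage has a last visit before the walk leaves $3Q$, so
\begin{equation}\label{lastexit}
E_xN_Q=\sum_{y\in Q}G(x,y)e_Q(y).
\end{equation}

\begin{lemma}\label{potential}
Let $Q$ have scale $L$ and center $z$.
\begin{enumerate}[(i)]
\item $G(x,y)\le\cK L^{-1/2}$ for all $y\in Q$ and $x\notin3Q$. If $L\le4$, this holds for all $x$.
\item $\capa(Q)\le\cK\sqrt L$.
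\item $E_xN_Q\le\cK(1+|x-z|/L)^{-2/5}$ for all $x$.
\item For all $f$ harmonic in $6Q$ with $\|f\|_\infty\le1$, and all $\ell\le L/4$,
$$\sum_{B\in\cB_\ell,\ B\cap Q\ne\emptyset}(\osc_Bf)^2\le\cK(L/\ell)^{3/5}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $L\ge4$, and let $g(x)$ be the expected number of visits to $y$ before leaving a large square $D$. For $t\ge0$ the function $(g-t)_+$ has finite support and satisfies $\cL(g-t)_+\ge-2\cdot\mathbf 1_{\{y\}}$. By \eqref{energy}, $\sum|\cL(g-t)_+|\le4$.

Let $B$ have scale $\ell$, with $y\notin3B$. Then $g$ is monotone in $3B$. Indeed, $\cL g\ge0$ there, with equality in $D$, and a path that reaches the complement of $D$ can be continued in $\{g=0\}$. Suppose $a=\min_Bg<b=\max_Bg$, and put
$$F=\phi\Big(\frac{g-a}{b-a}\Big)=\frac1{(b-a)^2}\int_a^b\phi''\Big(\frac{t-a}{b-a}\Big)(g-t)_+\,dt .$$
Then $\sum|\cL F|\le C/(b-a)$, and the same bound holds for $\sum\Gamma F$ by \eqref{energy}. So \eqref{PI} gives $\osc_Bg\le CK(B)\ell^{-1/2}$.

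For each $j\ge0$, cover the shell between $3\cdot2^jQ$ and $3\cdot2^{j+1}Q$ by boundedly many squares $B$ of scale $2^jL/4$. Each $3B$ misses $Q$. Adding the oscillations along a half-line from $x$ gives $g(x)\le\cK L^{-1/2}$, with $\cK$ independent of $x,y,D$. Let $D$ grow. The assertion for $L\le4$ follows because the walk, which can always go straight, leaves a square of bounded size in bounded expected time.

(ii) We may assume $L\ge64$. Let $h(x)$ be the probability of hitting $Q$ before leaving $3Q$. Then $\cL h=-2e_Q$ on $Q$, so $\sum\Gamma h=4\capa(Q)$. By \eqref{stokes}, $2\capa(Q)=|\oint h\,dH|$ for each square contour centered at $z$ with half-integer radius in $[3L/2,2L]$. Cut the contour into boundedly many segments crossing at most $L/32$ edges, apply Lemma \ref{young}, and average over the radius. A square $B\in\cB_\ell$ meets a fraction $O(\ell/L)$ of the contours. There are $O((L/\ell)^2)$ squares that meet one, and for each of them $h$ is harmonic in $3B$. By Cauchy--Schwarz, \eqref{PI}, \eqref{maximal} and \eqref{holder},
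\begin{align*}
\capa(Q)&\le\cK\sqrt L+C\sum_{\ell\le L/16}\omega(\ell)\Big(\sum_B(\osc_Bh)^2\Big)^{1/2}\\
&\le\cK\sqrt L+\cK\sum_{\ell\le L}\ell^{1/4}(L/\ell)^{1/8}\sqrt{\capa(Q)} .
\end{align*}
The last sum is $O(L^{1/4})$, and (ii) follows.

(iii) For $x\notin3Q$, take the largest $j\ge0$ with $x\notin3\cdot2^jQ$. Use \eqref{lastexit}, (ii), and (i) for $2^jQ$. If $\cK_j$ is the constant in (i) for $2^jQ$, then $\sup_j2^{-j/10}\cK_j$ is moderate, which gives the bound. For $x\in3Q$, use $E_xN_Q\le1+\sup_{x'\notin3Q}E_{x'}N_Q$.

(iv) Let $h^*$ and $\capa^*$ be the function and the capacity from (ii), for the square $2Q$ in the reversed environment. Then
$$\sum_{2Q}\Gamma f\le\sum h^*\cL(f^2)=\sum f^2\cL^*h^*\le2\capa^*(2Q)\le\cK\sqrt L .$$
Now sum \eqref{PI} over $B$ and use \eqref{maximal}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{scale}]
The first bound is Lemma \ref{potential}(i) for a square centered at $y$. Summing it over $y\in Q_k$ gives the second. For the third, decompose at the last visit to $Q_k$ before the first exit from $3Q_k$. By double stochasticity,
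$$\sum_{x\in Q_k}P_x(\text{leave $3Q_k$ by time }n)\le n\capa(Q_k).$$
Since $3Q_k\subset x+Q_{k+2}$, each term has mean at least $\PP(T_{k+2}\le n)$. Now use Lemma \ref{potential}(ii).
\end{proof}

In particular $|X_n|\to\infty$ almost surely, from every starting point. By Lemma \ref{potential}(iii),
\begin{equation}\label{return}
\PP(X\text{ visits $Q_i$ at or after }T_j)\le C2^{-2(j-i)/5}.
\end{equation}

\subsection{Auxiliary process}\label{sec:aux}

We shall write the angle as a sum of integrals of smooth one-forms along the path.

\begin{lemma}\label{line}
For each square $Q$ of scale $L$ there is a function $Z_Q$ of the path such that $\sup_xE_xZ_Q^p$ is moderate for every $p$, and
$$\sup_t\Big|\int_{X[0,t]}\alpha\Big|\le\big(L\|\alpha\|_\infty+L^2\|\nabla\alpha\|_\infty\big)Z_Q$$
for every $C^1$ one-form $\alpha$ supported in $Q$.
\end{lemma}

\begin{proof}
Put
$$Z=L^{-7/4}\#\{n:X_n\in3Q\}+\sum_{\ell\le L}(\ell/L)^{7/4}\sum_{B\in\cB_\ell,\ B\cap2Q\ne\emptyset}N_B .$$
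Let $a$ be $1/L$-Lipschitz and supported in $2Q$. We claim that for all $t_0<t_1<\cdots$,
\begin{equation}\label{variation}
\sum_i|a(X_{t_{i+1}})-a(X_{t_i})|^{7/4}\le CZ .
\end{equation}
Increments within single edges are controlled by the first term of $Z$, so we may take the times to be integers. A nonzero increment has an endpoint in $2Q$. If its endpoints are at sup-distance $\Delta\le4$, charge it to the first term again. Otherwise let $\ell\le L$ be the largest scale with $4\ell<\Delta$. The increment is at most $C\ell/L$. One endpoint lies in some $B\in\cB_\ell$ meeting $2Q$, and the other lies outside $3B$. This happens at most $2N_B$ times for each $B$, which proves \eqref{variation}.

Normalize $\alpha$ so that the bracket in the statement equals one. Then $\alpha=a_1d\xi_1+a_2d\xi_2$, where the $\xi_i$ are cut-off rescaled coordinates, and all four functions are $C/L$-Lipschitz and supported in $2Q$. Young's inequality \cite{Young} bounds $|\int_0^t(a-a(0))\,d\xi|$ by a constant times the product of the $7/4$-variation norms of $a$ and $\xi$. So we may take $Z_Q=C(1+Z^{8/7})$.

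By Lemma \ref{potential}(iii) and \eqref{maximal}, $\sum_BE_xN_B\le\cK(L/\ell)^{17/10}$ for all $x$ and $\ell$. A passage through a square of scale one has bounded expected duration, so this also controls the first term of $Z$. Hence $\sup_xE_xZ\le\cK$. Finally, $Z=\sum_n\zeta_n$, where $\zeta_n\ge0$ is determined by $X_0,\dots,X_n$, and $\sum_{m\ge n}\zeta_m$ is at most the value of $Z$ for the path shifted by $n$. Successive conditioning in $Z^p\le p!\sum_{n_1\le\dots\le n_p}\zeta_{n_1}\cdots\zeta_{n_p}$ gives $E_xZ^p\le p!\,\cK^p$.
\end{proof}

Fix a smooth $\chi$ supported in $[1/4,1]$ with $\sum_{k\in\Z}\chi(2^{-k}r)=1$ for $r>0$. For $k\ge0$ let
$$\alpha_k=\chi(2^{-k}|z-o|)\,d\arg(z-o),\qquad Y_k(t)=\int_{X[0,t]}\alpha_k,\qquad Y_k=Y_k(\infty).$$
Then $\theta_n=\sum_kY_k(n)$. The auxiliary process is $S_n=Y_0+\dots+Y_n$. Since $\alpha_k$ is supported in $Q_{k+1}$, Lemma \ref{line} gives
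\begin{equation}\label{moments}
\EE\sup_t|Y_k(t)|^p\le C_p .
\end{equation}
Reflection in the diagonal fixes $0$ and $o$ and reverses angles, so $\EE Y_k=\EE\theta_n=0$.

\subsection{Asymptotic independence of scales}\label{sec:mixing}

The lines near the origin pass through every scale, so different scales do not have independent environments. We overcome this by moving the center $o$.

Let $(a_m)_{m\ge0}$ be a finitely supported sequence in $[-1,1]$, with $a_m=a_0\in\{0,1\}$ for all $m<k$. We call
$$\Phi=\exp\Big(\ii a_0\arg(X_0-o)+\ii\sum_ma_mY_m\Big)$$
a \emph{phase of level $k$}.

\begin{lemma}\label{mixing}
Let $\Phi$ be a phase of level $k$, let $i<k$, and let $\Xi$ be a function of $Y_0,\dots,Y_i$ with $|\Xi|\le1$. Then
$$|\EE[\Xi\Phi]-\EE\Xi\,\EE\Phi|\le C2^{-c(k-i)} .$$
If $a_0=1$, then also $|\EE\Phi|\le C2^{-ck}$.
\end{lemma}

\begin{proof}
Throughout we may assume that the differences of indices are large. Let $f(x)=E_x\Phi$. If $X_0\in Q_{k-4}$, then $\sum a_m\alpha_m=a_0\,d\arg(z-o)$ along the first step, so deleting that step leaves $\Phi$ unchanged. Thus $f$ is harmonic in $Q_{k-4}$.

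\emph{Step 1: moving the center.} For a vertex $y\in Q_k$, a superscript $y$ means that $o$ is replaced by $o+y$. We have
$$\Phi=\lim_{t\to\infty}\exp\Big(\ii a_0\arg(X_t-o)+\ii\sum_{m\ge k}(a_m-a_0)Y_m(t)\Big),$$
and the angle between $X_t-o$ and $X_t-o-y$ tends to zero. Hence
$$|\Phi^y-\Phi|\le2\sum_{m\ge k}\sup_t|Y_m^y(t)-Y_m(t)|.$$
For the form $\alpha_m^y-\alpha_m$, the bracket in Lemma \ref{line} is $O(|y|2^{-m})$. Therefore
\begin{equation}\label{shift}
\EE\|f^y-f\|_\infty\le C|y|2^{-k}.
\end{equation}

\emph{Step 2: moving the starting point.} Let $j<k$ and $l=\lfloor(j+k)/2\rfloor$. For $y\in2^j\Z^2\cap Q_l$, translation invariance and \eqref{shift} give
$$\EE\osc_{Q_j}f=\EE\osc_{y+Q_j}f^y\le\EE\osc_{y+Q_j}f+C2^{l-k}.$$
Apply Lemma \ref{potential}(iv) in $Q_l$ to the real and imaginary parts of $f$. By Cauchy--Schwarz, the average of $\osc_{y+Q_j}f$ over $y$ is at most $\cK2^{-7(l-j)/10}$. So
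\begin{equation}\label{oscf}
\EE\osc_{Q_j}f\le C2^{-(k-j)/3}\qquad(0\le j<k).
\end{equation}
If $a_0=1$, a quarter turn about $o$ shows that $\EE f(1,0)=\ii\,\EE f(0,0)$. With \eqref{oscf} for $j=0$, this proves the last assertion.

\emph{Step 3: forgetting the inner lines.} Keep $j$ and $l$ as in Step 2. Let $\mathcal F^y$ be generated by the directions of the lines meeting $Q_j-y$. Choose at least $2^{l-j}/3$ points $y$ on the diagonal of $Q_l$, at spacing $3\cdot2^j$ in each coordinate. Their $\sigma$-fields are independent, so the variables $\EE[f(0)\mid\mathcal F^y]-\EE\Phi$ are projections of $f(0)$ on orthogonal subspaces. One of them has $L^2$ norm at most $C2^{-(l-j)/2}$. By translation invariance, $\EE[f^y(y)\mid\mathcal F^0]-\EE\Phi$ has the same norm. Also $|f^y(y)-f(0)|\le\|f^y-f\|_\infty+\osc_{Q_l}f$. By \eqref{shift} and \eqref{oscf},
\begin{equation}\label{forget}
\EE\big|\EE[f(0)\mid\mathcal F^0]-\EE\Phi\big|\le C2^{-c(k-j)}.
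\end{equation}

\emph{Step 4.} Take $j=\lfloor(i+k)/2\rfloor$, and let $\Xi'$ be $\Xi$ evaluated at $Y_0(T_j),\dots,Y_i(T_j)$. By \eqref{return}, $\PP(\Xi'\ne\Xi)\le C2^{-c(k-i)}$. By the Markov property and \eqref{oscf},
$$\EE[\Xi'\Phi]=\EE[\Xi'f(X_{T_j})]=\EE\big[E_0[\Xi']\,f(0)\big]+O(2^{-c(k-i)}).$$
Since $E_0[\Xi']$ is $\mathcal F^0$-measurable, \eqref{forget} completes the proof.
\end{proof}

Apply the lemma with $\Xi=e^{\ii tY_i}$ and $\Phi=e^{\ii tY_k}$, where $0<t\le1$. By \eqref{moments}, $\EE[\Xi\Phi]-\EE\Xi\,\EE\Phi=-t^2\EE[Y_iY_k]+O(t^3)$. Optimizing $t$ gives
\begin{equation}\label{cov}
|\EE[Y_iY_k]|\le C2^{-c|k-i|}.
\end{equation}

\subsection{Winding of the random walk on $\mathbb M$}\label{sec:wind}

The bound \eqref{cov} still allows the contributions of successive scales to cancel. We exclude this using the rotational symmetry, through the last assertion of Lemma \ref{mixing}. The decomposition of the variance is modeled on the IMS localization formula \cite{CFKS}.

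\begin{lemma}\label{variance}
For all large $n$ we have $cn\le\EE S_n^2\le Cn$.
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{cov}. Choose a Lipschitz $w:\R\to[0,1]$, supported in $[0,3]$ and equal to one on $[1,2]$, with $\sum_{\nu\in\Z}w(x-2\nu)^2=1$. For a large even $m$, put $w_\nu(k)=w(k/m-2\nu)$ and $R_\nu=\sum_{k=0}^nw_\nu(k)Y_k$. By \eqref{cov},
\begin{equation}\label{IMS}
\sum_\nu\EE R_\nu^2=\EE S_n^2-\frac12\sum_{i,k\le n}\EE[Y_iY_k]\sum_\nu(w_\nu(i)-w_\nu(k))^2\le\EE S_n^2+\frac{Cn}{m^2}.
\end{equation}

Suppose $\nu\ge0$ and $(2\nu+3)m\le n$. Let $\Phi^+$ have coefficients $a_k=1$ for $k\le(2\nu+2)m$ and $a_k=w_\nu(k)$ afterwards. Let $\Phi^-$ have coefficients $1-w_\nu(k)$ for $k\le(2\nu+1)m$ and zero afterwards. Then $e^{\ii R_\nu}=\overline{\Phi^-}\Phi^+$. Here $\Phi^+$ is a phase of level $(2\nu+2)m$ with $a_0=1$, and $\Phi^-$ involves only indices up to $(2\nu+1)m$. The two parts of Lemma \ref{mixing} give $|\EE e^{\ii R_\nu}|\le C2^{-cm}\le1/2$. Hence
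$$\EE R_\nu^2\ge2(1-\EE\cos R_\nu)\ge1 .$$
So \eqref{IMS} yields $\EE S_n^2\ge n/(2m)-2-Cn/m^2$. It remains to fix $m$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first treat $S_n$ by Bernstein's block method. Put $s_n^2=\EE S_n^2$. Split $\{0,\dots,n\}$ into blocks of length $b=\lfloor n^{1/8}\rfloor$, separated by gaps of length $g=\lfloor\log^2n\rfloor$, and a remainder of length at most $b+g$. Let $R_1,\dots,R_N$ now denote the sums of the $Y_k$ over the blocks. By \eqref{cov}, the sum over all other indices has variance $o(n)$, and $\sum_\nu\EE R_\nu^2=s_n^2+o(n)$.

Fix $t\in\R$. Removing the last block repeatedly by Lemma \ref{mixing}, with $a_0=0$, we get
$$\Big|\EE e^{\ii t\sum_\nu R_\nu/s_n}-\prod_\nu\EE e^{\ii tR_\nu/s_n}\Big|\le CN2^{-cg}\to0 .$$
By \eqref{moments} and Lemma \ref{variance}, $s_n^{-3}\sum_\nu\EE|R_\nu|^3\le Cb^2/\sqrt n\to0$. Lyapunov's theorem shows that the product tends to $e^{-t^2/2}$. Thus $S_n/s_n$ is asymptotically standard normal.

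Now put $k=\lfloor\frac23\log_2n\rfloor$ and write
$$\theta_n-S_k=\sum_{i\le k}(Y_i(n)-Y_i)+\sum_{i>k}Y_i(n).$$
For $i\le k$, let $j=\lfloor(i+k)/2\rfloor$. The $i$-th term vanishes if $T_j\le n$ and the walk avoids $Q_{i+1}$ from time $T_j$ on. For $i>k$, it vanishes if $T_{i-5}>n$. By Proposition \ref{scale} and \eqref{return}, the $i$-th term is nonzero with probability at most $C2^{-c|i-k|}$. With \eqref{moments} and Cauchy--Schwarz, this shows that $\theta_n-S_k$ is bounded in $L^2(\PP)$. The theorem follows.
\end{proof}

\section{Random walk on a planar graph}\label{sec:planar}

\subsection{Total positivity}

We use two classical results. A Markov chain with absorbing boundary points satisfies Fomin's identity \cite[Theorem 7.1]{Fomin}. For distinct starting points $z_1,\dots,z_r$ and distinct boundary points $y_1,\dots,y_r$,
\begin{equation}\label{fomin}
\det\big(P_{z_i}(\text{absorbed at }y_j)\big)_{i,j}=\sum_{\pi}\operatorname{sgn}(\pi)\,P(\mathcal E_\pi).
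\end{equation}
Here independent chains start from the $z_i$. The event $\mathcal E_\pi$ is that the $i$-th chain ends at $y_{\pi(i)}$ for each $i$, and that the $j$-th chain avoids the loop erasure of the $i$-th whenever $i<j$.

A sequence $(p_k)_{k\in\Z}$ is \emph{totally positive} if all minors of $(p_{j-i})_{i,j}$ are nonnegative. Edrei's theorem \cite{Edrei} states that if such a sequence is not of the form $c\rho^k$, then in an annulus of convergence
\begin{equation}\label{edrei}
\sum_kp_kz^k=Cz^me^{az+a'/z}\prod_{i\ge1}\frac{(1+b_iz)(1+b_i'/z)}{(1-g_iz)(1-g_i'/z)}.
\end{equation}
Here $m\in\Z$, and the other parameters are nonnegative with finite sum.

\begin{proof}[Proof of Theorem \ref{structure}]
Stop each edge at its first point on $\partial D$, make these points absorbing, and keep only the finitely many reachable states. Remove from $\overline D$ a small disc about $o$ that misses the graph, and lift the chain to the universal cover of the resulting annulus. This cover is a strip. Let $x_i$ be the lift of $x_0$ with its argument increased by $2\pi i$. The lifts of the arc from $o$ to $x_0$ join the $x_i$, in order, to one side of the strip, and meet the graph nowhere else. The absorbing points lie on the other side, ordered by argument.

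Take increasing starting points among the $x_i$ and increasing absorbing points. On $\mathcal E_\pi$ the loop erasures are disjoint, so planarity forces $\pi$ to be the identity. Thus the determinant \eqref{fomin} is nonnegative. One may apply \eqref{fomin} to the chain killed outside a finite part of the strip and pass to the limit.

Group the absorbing points into blocks, block $j$ consisting of those with argument in $[2\pi j,2\pi(j+1))$. The chain from $x_i$ ends in block $j$ with probability $P(W=j-i)$. By multilinearity in the columns, $p_k=P(W=k)$ is totally positive. It is summable, so \eqref{edrei} applies.

The exit time has exponential tails, so $Ez^W$ converges near the unit circle. It is a rational function, since first-step analysis gives a finite linear system with Laurent polynomial coefficients that is nonsingular at $z=1$. Therefore $a=a'=0$, the product is finite, and all $g_i,g_i'$ are less than one. After normalization at $z=1$, each factor is the generating function of plus or minus a Bernoulli or geometric variable. Finally, the negative of a Bernoulli variable is a Bernoulli variable minus one.
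\end{proof}

\subsection{Scaling limits of winding numbers}

\begin{proof}[Proof of Theorem \ref{limits}]
Let $v_n$ be the variance of $W_n$. For $p\ge2$, a Bernoulli or geometric variable of variance $v$ has $p$-th cumulant at most $C_p(v+v^{p/2})$ in absolute value. By Theorem \ref{structure},
$$E|W_n-EW_n|^p\le C_p(1+v_n)^{p/2}.$$
Apply the Paley--Zygmund inequality to the squared difference of two independent copies of $W_n$. Tightness then forces $v_n=O(b_n^2)$, and hence $EW_n-a_n=O(b_n)$. So all moments of $(W_n-a_n)/b_n$ are bounded, and they converge.

Let $c_{n,1},c_{n,2},\dots$ be the means of the variables $\varepsilon_j\gamma_j/b_n$, listed by decreasing absolute value and padded with zeros. Then $\sum_jc_{n,j}^2\le v_n/b_n^2$. Along a subsequence, $c_{n,j}\to c_j$ for every $j$, and $v_n/b_n^2\to\sigma^2+\sum_jc_j^2$ for some $\sigma\ge0$. Let $p\ge3$. The contribution of the first $J$ geometric variables to the $p$-th cumulant of $W_n/b_n$ tends to $(p-1)!\sum_{j\le J}c_j^p$. All other summands together contribute $O((J^{-1/2}+b_n^{-1})^{p-2})$. Thus the limit has the cumulants of \eqref{PF}, a law that is determined by its moments.

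For the converse, draw nested directed triangles around $o$, each with a marked vertex, and join consecutive marked vertices by edges directed outward. At a marked vertex, the chain either goes once around its triangle or moves outward. Up to a constant, its winding number is then any prescribed finite sum of independent signed geometric variables. A triangle with mean $|c_j|b_n$ produces $c_j\mathbf e_j$ in the limit, and $\lfloor\sigma^2b_n^2/2\rfloor$ triangles with mean one produce $\sigma Z$ after centering. A diagonal argument gives every law \eqref{PF}.
\end{proof}

\appendix

\section{Level curves of the stream function}\label{app:A}

In both appendices we rescale so that $Q=[-1,1]^2$. Lengths are divided by $L$, and $U,V,H,\omega$ and $\int F\,dH$ are divided by $\sqrt L$. An \emph{$r$-square} is a member of $\cB_{rL}$. The number $M$ is a large power of two. An event is \emph{negligible} if, for every $p$, its probability is at most $C_pM^{-p}$. By \eqref{holder}, outside a negligible event,
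\begin{equation}\label{A1}
\omega(r)\le Mr^{0.49}\qquad(0<r\le6).
\end{equation}

The proof of the next lemma adapts the method of sparse straight runs of Aizenman and Burchard \cite{AB}. Extra care is needed because squares in the same row or column are dependent.

\begin{lemma}\label{fractal}
There is $d\in(1,2)$ such that the following holds outside a negligible event, uniformly in $L$ and in $r_*\in[L^{-1/2},M^{-12}]$. Every arc $\gamma\subset2Q$ of diameter at least $1$ with $\osc_\gamma H\le r_*$ carries a probability measure $\nu$ such that
$$\nu(B)\le M^{23}r^d\quad\text{for every $r$-square $B$ with }r_*\le r\le1 .$$
\end{lemma}

\begin{proof}
Let $q$ be a large absolute integer. Put $b=q+1/4$ and $s_k=M^{-8}b^{-k}$. We only use indices with $s_k\ge r_*$. Then $s_kL\ge M^{12}$, so rounding to the lattice is harmless below.

\emph{Step 1: subdivision.} A \emph{$k$-arc} is a subarc of $\gamma$ that runs from a point $z_0$ to the first later point $z'$ at distance $s_k$ from $z_0$. As long as $|z'-z_i|\ge s_k/q$, let $z_{i+1}$ be the last point of the $k$-arc at distance $s_k/q$ from $z_i$, and call the $(k+1)$-arc starting at $z_i$ a \emph{child}. There are at least $q$ children. After $z_{i+1}$, the arc stays at distance at least $s_k/q$ from $z_i$. So distinct children are at least $s_k(1/q-1/b)$ apart.

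Suppose there are exactly $q$ children. The polygon $z_0,\dots,z_q,z'$ then has length less than $(1+1/q)s_k$, so it stays within $s_k/\sqrt q$ of the line through $z_0$ and $z'$. Hence every point of the chord $[z_0,z']$ is within $2s_k/\sqrt q$ of the $k$-arc.

For a lattice point $w$, let $D_k=w+[-3s_k,3s_k]^2$. Say that $k$ is \emph{flat at $w$} if there are $h\in\R$ and a segment of length $s_k$ in $D_k$, all of whose points are within $2s_k/\sqrt q$ of $D_k\cap\{|H-h|\le r_*\}$. We have shown that a $k$-arc in $D_k$ has at least $q+1$ children unless $k$ is flat at $w$.

\emph{Step 2: few scales are flat.} We claim that for $q$ large,
\begin{equation}\label{LD}
\PP(\text{at least $n/4$ of $0,\dots,n-1$ are flat at }w)\le b^{-10n}.
\end{equation}
Put $\tau_k=q^{-1/5}\sqrt{s_k}$, so that $r_*\le\tau_k$. Let $\Omega_k$ be the sum of the oscillations of $U$ and $V$ on the projections of $D_k$. Removing the projections of $D_{k+1}$ leaves four intervals; let $\Omega_k'$ be the sum of the oscillations on these. Since $\Omega_k\le\Omega_k'+\Omega_{k+1}$,
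$$\sum_{k=1}^n\frac{\Omega_k}{\sqrt{s_k}}\le2\sum_{k=1}^{n-1}\frac{\Omega_k'}{\sqrt{s_k}}+2\frac{\Omega_n}{\sqrt{s_n}} .$$
The $n$ fractions on the right are independent, with exponential moments bounded uniformly in $q$. If $\Omega_{k+1}>\tau_k$, then $\Omega_{k+1}/\sqrt{s_{k+1}}>q^{3/10}$. So the probability that this occurs for at least $n/8$ values of $k<n$ is at most $C^n\exp(-q^{3/10}n/16)$.

Define $H_k=U_k+V_k$ by deleting the increments of $U$ and $V$ on the projections of $D_{k+1}$, keeping the values at $w$. Then $|H-H_k|\le\Omega_{k+1}$. Suppose that $k$ is flat and $\Omega_{k+1}\le\tau_k$. Then one of the following occurs.
\begin{enumerate}[(a)]
\item $U_k$ or $V_k$ oscillates by more than $\tau_k$ on an interval of length $2s_k/\sqrt q$ in a projection of $D_k$.
\item $H_k$ oscillates by at most $12\tau_k$ on a segment of length at least $s_k/2$ whose endpoints belong to a fixed net of mesh $s_k/\sqrt q$ in $D_k$.
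\end{enumerate}
Indeed, if (a) fails, then $|H_k-h|\le4\tau_k$ on the segment in the definition of flatness, and $|H_k-h|\le6\tau_k$ after its endpoints are moved to the net.

Event (a) has probability at most $C\sqrt q\exp(-cq^{1/10})$. For (b), cut each of the $O(q^2)$ segments into $\lfloor q^{1/3}\rfloor$ equal pieces, rounding the division points to the lattice. The increments of $H_k$ over the pieces are independent sums of signs. Each has variance at least $cs_kq^{-1/3}$, because the deleted intervals have length $O(s_k/q)$. As $q^{-1/6}\gg q^{-1/5}$, each increment is at most $13\tau_k$ in absolute value with probability at most $1/2$. So (a) or (b) occurs with probability at most $\exp(-q^{1/20})$.

These events are independent for different $k$. At least $n/8$ of them occur with probability at most $2^n\exp(-q^{1/20}n/8)$. This proves \eqref{LD}.

\emph{Step 3: finding a good square.} Let $n_0$ be least with $b^{-n_0}\le M^{-3}$, and let $n_1$ be largest with $s_{n_1}\ge r_*$. Call an $s_0$-square $B$ \emph{good} if, for each $n\in[n_0,n_1]$, the event in \eqref{LD} fails at every $w$ of a fixed net of mesh $s_n$ in $2B$. Otherwise call it \emph{bad}. This depends only on the lines meeting $6B$, and $\PP(B\text{ is bad})\le CM^{-24}$.

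There are $O(M^{16})$ such squares meeting $2Q$. Fix an integer $p\ge1$. The probability that there are $p$ bad squares whose dilates $6B$ have pairwise disjoint projections on both axes is at most $(CM^{-8})^p$. If there are none, all bad squares lie in $p$ vertical and $p$ horizontal strips of width $Cs_0$. We may also assume \eqref{A1}, and that $U$ and $V$ oscillate by at least $1/M$ on every subinterval of $[-2,2]$ of length $1/(4p+4)$. The latter fails with probability at most $Cp\exp(-cM^2/p)$.

Say the horizontal extent of $\gamma$ is at least $1/2$. Then some subarc avoids the vertical strips and projects onto an interval $I$ of length $1/(4p+4)$. If it were contained in the horizontal strips, we would have $\osc_IU\le\omega(Cps_0)+r_*<1/M$ for large $M$. So $\gamma$ meets a good square.

\emph{Step 4: the measure.} Take a $0$-arc starting in a good square, reversing $\gamma$ if necessary. Give it mass one, and divide the mass of each arc equally among its children. Let $\nu$ put the mass of each $n_1$-arc at its starting point. For large $q$ we have $q^{1/4}(q+1)^{3/4}=b^d$ with $d\in(1,2)$.

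Let $n_0\le n\le n_1$. Given an $n$-arc, choose a net point $w$ within $s_n$ of it. Its $k$-th generation ancestor lies in $D_k$, so by Step 1 its mass is at most $b^{-dn}$. Distinct $n$-arcs are at least $cs_n$ apart. For $r_*\le r\le s_{n_0}$, choose $n$ with $r\le s_n<br$. An $r$-square meets boundedly many $n$-arcs, so its mass is at most $C(r/s_0)^d\le M^{23}r^d$. For $r>s_{n_0}$ we have $M^{23}r^d\ge1$.
\end{proof}

\section{Proof of Lemma \ref{key}}\label{app:B}

Decreasing $d$ in Lemma \ref{fractal}, we may write $d=1+4\kappa$, where $1/\kappa\ge100$ is an integer. Choose $m$ with $4\kappa(1+2\kappa)^m\ge1$. Let $a$ be a large multiple of $\kappa^{-m}$, and put
$$r_0=M^{-a},\qquad r_{i+1}=r_i^{1+2\kappa}\ \ (i<m),\qquad\rho=r_m^4,\qquad n=\rho^{-22}.$$
Define $A$ by $M^A=n^3$. Outside a negligible event, we have \eqref{A1}, the conclusion of Lemma \ref{fractal} with $r_*=r_m$, and the following.
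\begin{enumerate}[(E1)]
\item $\omega(r_i)\le M\sqrt{r_i}$ for $0\le i\le m$.
\item $U$ and $V$ oscillate by at least $1/M$ on each of $[1,2]$ and $[-2,-1]$.
\item Let $i<m$, let $B$ be an $r_i$-square meeting $2Q$, and let $I$ be an interval of length $\sqrt{r_{i+1}}$. At most $M(r_i/r_{i+1})^{3/2}$ of the $r_{i+1}$-squares meeting $B$ have a center $z$ with $H(z)\in I$.
\end{enumerate}
The first two are standard random walk bounds. For (E3), sample $V$ at spacing $r_{i+1}$. From any starting value, its $k$-th sample lies in a given interval of length $2\sqrt{r_{i+1}}$ with probability $O(k^{-1/2})$. By the Markov property, the number of the next $4r_i/r_{i+1}$ samples that lie within $\sqrt{r_{i+1}}$ of a given sample has an exponential tail on the scale $(r_i/r_{i+1})^{1/2}$. Take a union bound over the given sample, of which there are polynomially many in $M$. Then sum over the $O(r_i/r_{i+1})$ columns.

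Fix such an environment, and suppose that $F$ is as in the lemma. Extend $F$ piecewise linearly by cutting each face along a diagonal. We only use \emph{generic} levels, meaning those not taken at a vertex or at the midpoint of an edge. Their level sets in $2Q$ consist of disjoint polygonal loops and arcs, the arcs ending on the boundary.

\medskip
\emph{Step 1: ordered level curves.} Let $t\in(0,1)$ be generic. By monotonicity, no loop at level $t$ encloses a minimizer or a maximizer of $F$ on $Q$. Such points are separated by the level set, so some arc at level $t$ joins $Q$ to $\partial(2Q)$. It crosses $\mathcal R=[1,2]\times[-2,2]$, or one of its three rotations, the short way. Two levels more than $1/5$ apart use the same rectangle. We take it to be $\mathcal R$; the other cases are identical.

Between two left-right crossings of $\mathcal R$ at different levels, there is a crossing at each intermediate generic level. So there are disjoint crossings $\gamma_0,\dots,\gamma_n$, arranged in vertical order, at generic levels $t_j=t_0+j/(6n)$. For any square $B$,
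\begin{equation}\label{count}
|j-j'|\le6n\osc_BF\quad\text{whenever $\gamma_j$ and $\gamma_{j'}$ meet }B .
\end{equation}

\medskip
\emph{Step 2: $H$ is almost constant on most of these curves.} Divide $\mathcal R$ into vertical strips of width $\rho$, and also into horizontal ones. Choose a dual line in each strip. For a function $f$, put
$$\mathcal Y(f)=\sum_{\text{chosen lines }\Lambda}\ \sum_{r\le4\rho^{20}}\omega(r)\sum_{r\text{-squares $B$ meeting }\Lambda\cap\mathcal R}\osc_Bf .$$
If the lines are chosen uniformly, an $r$-square meets $O(r/\rho)$ of them on average. By \eqref{regular} and Cauchy--Schwarz, $\sum_B\osc_BF\le C\sqrt M\,r^{-5/4-\kappa/2}$. So by \eqref{A1} we can choose the lines with
$$\mathcal Y(F)\le CM^{3/2}\rho^{-1}\sum_{r\le4\rho^{20}}r^{1/5}\le\rho^2 .$$

Let $F_j=\phi(6n(F-t_j))$ for $0\le j<n$. Since $\sum_j\osc_BF_j\le Cn\osc_BF$, all but $C\rho n$ indices satisfy $\mathcal Y(F_j)\le\rho$. Cut the chosen lines, within $\mathcal R$, into $O(\rho^{-21})$ pieces of length at most $\rho^{20}$. The indices of the curves that meet one piece form an interval. So for all but $C\rho^{-21}=C\rho n$ indices $j$, every piece that meets $\gamma_j$ also meets $\gamma_{j+1}$. Call $j$ \emph{admissible} if it has both properties. At least $n/2$ indices are admissible.

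Fix an admissible $j$. Each piece that meets $\gamma_j$ contains a segment joining $\gamma_j$ to $\gamma_{j+1}$ and otherwise avoiding both. On such a segment, $|\int F_j\,dH|\le C\rho$ by Lemma \ref{young}. Two disjoint such segments, together with subarcs $\eta\subset\gamma_j$ and $\eta'\subset\gamma_{j+1}$, form a Jordan curve in $\mathcal R$. By \eqref{stokes}, \eqref{chain} and \eqref{small}, the integral of $F_j\,dH$ around it is $O(n^2M^{-A})=O(1/n)$.

Write $\nabla_eF$ for the increment of $F$ along $e$. If $e$ is crossed by $\gamma_j$, then $F_j(e^+)\le Cn^2|\nabla_eF|^2$, because $\phi(s)\le Cs^2$. Likewise $1-F_j(e^+)\le Cn^2|\nabla_eF|^2$ if $e$ is crossed by $\gamma_{j+1}$. A level curve crosses each edge at most once. So \eqref{small} gives
$$\int_\eta F_j\,dH=O(1/n),\qquad\int_{\eta'}F_j\,dH=\int_{\eta'}1\,dH+O(1/n).$$
The last integral is the increment of $H$ along $\eta'$, up to $O(L^{-1/2})$. Hence the values of $H$ on the two pieces differ by $O(\rho)$. If the two segments intersect, the same follows from \eqref{A1}. Every point of $\gamma_j$ is within $C\rho$ of a piece that meets $\gamma_j$. By \eqref{A1},
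\begin{equation}\label{level}
\osc_{\gamma_j}H\le CM\rho^{0.49}\le r_m .
\end{equation}
Let $h_j$ be the value of $H$ at some point of $\gamma_j$.

\medskip
\emph{Step 3: the heights $h_j$ vary slowly.} Let $J_j$ be the projection of $\gamma_j$ on the vertical axis. Its projection on the horizontal axis is $[1,2]$. For admissible $j$, \eqref{level} gives
\begin{equation}\label{extrema}
\Big|\max_{J_j}V+\min_{[1,2]}U-h_j\Big|\le r_m,\qquad\Big|\min_{J_j}V+\max_{[1,2]}U-h_j\Big|\le r_m .
\end{equation}
By (E2), $\osc_{J_j}V\ge1/(2M)$, so $J_j$ has length at least $M^{-5}$ by \eqref{A1}. Hence there is a set $\mathcal J$ of at least $M^{-6}n$ admissible indices whose intervals have a common point.

The curves are ordered, so both endpoints of $J_j$ are monotone in $j$. Thus $J_j\subset J_i\cup J_k$ for $i\le j\le k$ in $\mathcal J$. By \eqref{extrema},
$$\min(h_i,h_k)-2r_m\le h_j\le\max(h_i,h_k)+2r_m .$$
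Suppose the height at the first index of $\mathcal J$ is at most the height at the last; the other case is symmetric. The left inequality shows that no height is more than $2r_m$ below the first one. The right inequality then gives $h_i\le h_j+4r_m$ for all $i\le j$ in $\mathcal J$. So on $\mathcal J$, the sequence $h$ is within $4r_m$ of its running maximum $\tilde h$. Extend $\tilde h$ to a nondecreasing function on $\Z$, with total increase at most $CM$.

Put $w_i=\lceil6n\sqrt{r_{i+1}}\rceil$. Call $j\in\mathcal J$ \emph{steady} if
\begin{equation}\label{steady}
\tilde h_{j+w_i}-\tilde h_{j-w_i}\le M^8\sqrt{r_{i+1}}\quad\text{for all }i<m .
\end{equation}
The sum over $j$ of the left side is at most $CMw_i$. So at most $CmM^{-7}n$ indices violate \eqref{steady}, and at least $M^{-7}n$ are steady.

\medskip
\emph{Step 4: counting squares.} This step is in the spirit of the bound on monotone subsequences of a random walk in \cite{ABP}. By \eqref{level}, each steady curve carries a measure as in Lemma \ref{fractal}. Let $\lambda$ be the average of these probability measures. By \eqref{count}, for each $r_i$-square $B$,
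\begin{equation}\label{lambda}
\lambda(B)\le M^{30}r_i^{1+4\kappa}\big(6\osc_BF+1/n\big).
\end{equation}

For $0\le i\le m$, call an $r_i$-square meeting $2Q$ \emph{heavy} if $\osc_BF\ge r_i^{1/2+\kappa}$. By \eqref{regular}, the sum of $\osc_BF$ over the heavy $r_i$-squares is at most $Mr_i^{-1-2\kappa}$. So the union of all heavy squares has $\lambda$-mass at most
\begin{equation}\label{heavy}
7(m+1)M^{31}r_0^{2\kappa}.
\end{equation}

Let $E$ be the set of points on steady curves that lie in no heavy square. Let $\mathcal N_i$ be the number of $r_i$-squares meeting $E$. If $B$ is one of them and $i<m$, then $\osc_BF<\sqrt{r_{i+1}}$. By \eqref{count}, \eqref{level} and \eqref{steady}, the values of $H$ on $E\cap B$ lie in an interval of length $CM^8\sqrt{r_{i+1}}$. By (E1), the same is true at the centers of the $r_{i+1}$-squares meeting $E\cap B$. So (E3) gives
$$\mathcal N_{i+1}\le M^{10}(r_i/r_{i+1})^{3/2}\mathcal N_i .$$
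Now use $\mathcal N_0\le Cr_0^{-2}$, the bound \eqref{lambda} for $i=m$, and $r_m^{4\kappa}\le r_0$. We get
\begin{equation}\label{light}
\lambda(E)\le Cr_0^{-2}M^{10m}(r_0/r_m)^{3/2}\cdot M^{30}r_m^{3/2+4\kappa}\le CM^{10m+30}r_0^{1/2}.
\end{equation}
If $a$ was chosen large in terms of $m$ and $\kappa$, then \eqref{heavy} and \eqref{light} add up to less than one for all large $M$. This is impossible, since $\lambda$ is a probability measure. \qed

\begin{thebibliography}{99}

\bibitem{AB} M. Aizenman and A. Burchard, \emph{H\"older regularity and dimension bounds for random curves}, Duke Math. J. \textbf{99} (1999), 419--453.

\bibitem{ABP} O. Angel, R. Balka and Y. Peres, \emph{Increasing subsequences of random walks}, Math. Proc. Cambridge Philos. Soc. \textbf{163} (2017).

\bibitem{Belisle} C. B\'elisle, \emph{Windings of random walks}, Ann. Probab. \textbf{17} (1989), 1377--1402.

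\bibitem{BHP} G. Bosi, Y. Hu and Y. Peres, \emph{Recurrence and windings of two revolving random walks}, arXiv:1807.03498.

\bibitem{BP} A. Bou-Rabee and Y. Peres, \emph{The randomly oriented Manhattan lattice in 2D is transient}, arXiv:2609.07621.

\bibitem{Budd} T. Budd, \emph{Winding of simple walks on the square lattice}, arXiv:1709.04042.

\bibitem{CP} M. Campanino and D. Petritis, \emph{Random walks on randomly oriented lattices}, Markov Process. Related Fields \textbf{9} (2003), 391--412.

\bibitem{CPP} S. H. Chan, I. Pak and G. Panova, \emph{Log-concavity in planar random walks}, Combinatorica \textbf{42} (2022).

\bibitem{CFKS} H. L. Cycon, R. G. Froese, W. Kirsch and B. Simon, \emph{Schr\"odinger operators}, Springer, 1987.

\bibitem{DK} B. Drossel and M. Kardar, \emph{Winding angle distributions for random walks and flux lines}, arXiv:cond-mat/9601029.

\bibitem{Edrei} A. Edrei, \emph{On the generating function of a doubly infinite, totally positive sequence}, Trans. Amer. Math. Soc. \textbf{74} (1953), 367--383.

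\bibitem{Fomin} S. Fomin, \emph{Loop-erased walks and total positivity}, Trans. Amer. Math. Soc. \textbf{353} (2001), 3563--3583.

\bibitem{Kenyon} R. Kenyon, \emph{The Laplacian on planar graphs and graphs on surfaces}, arXiv:1203.1256.

\bibitem{LP} T. Lam and P. Pylyavskyy, \emph{Total positivity in loop groups I: whirls and curls}, arXiv:0812.0840.

\bibitem{LTV} S. Ledger, B. T\'oth and B. Valk\'o, \emph{Random walk on the randomly-oriented Manhattan lattice}, Electron. Commun. Probab. \textbf{23} (2018), 1--11.

\bibitem{MdM} G. Matheron and G. de Marsily, \emph{Is transport in porous media always diffusive? A counterexample}, Water Resour. Res. \textbf{16} (1980), 901--917.

\bibitem{Nguyen} T.-M. Nguyen, \emph{Superdiffusive invariance principles for the 3D Manhattan walk and the Matheron--de Marsily model}, arXiv:2612.38053.

\bibitem{Redner} S. Redner, \emph{Superdiffusive transport due to random velocity fields}, Physica D \textbf{38} (1989), 287--290.

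\bibitem{Schoenberg} I. J. Schoenberg, \emph{On P\'olya frequency functions I}, J. Analyse Math. \textbf{1} (1951), 331--374.

\bibitem{Spitzer} F. Spitzer, \emph{Some theorems concerning 2-dimensional Brownian motion}, Trans. Amer. Math. Soc. \textbf{87} (1958), 187--197.

\bibitem{Young} L. C. Young, \emph{An inequality of the H\"older type, connected with Stieltjes integration}, Acta Math. \textbf{67} (1936), 251--282.

\end{thebibliography}

\end{document}
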